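# Random $(C,F)$-constructions and minimal self-joinings for actions of amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every countably infinite amenable group $G$ has a free probability preserving action which is mixing of all orders and has minimal self-joinings of all orders. There are continuum many pairwise disjoint such actions. Minimal self-joinings are, moreover, generic in the Polish space of shift-invariant measures on $\{0,1\}^G$ that are mixing of all orders. No tiling property of $G$ is assumed: the proof uses a random $(C,F)$-construction in which the tiles may overlap. It follows that $G$ has a free prime action if and only if $G$ has no non-trivial finite normal subgroup, and that $G$ has weakly isomorphic mixing actions which are not isomorphic.

## 0. Introduction

The goal of this paper is to find, for every countably infinite amenable group $G$, a counterpart of Rudolph's transformation with minimal self-joinings [Ru]. Consider a free action $T=(T_g)_{g\in G}$ on a standard probability space $(X,\mu)$. There is an obvious way to couple $m$ copies of it: split the copies into independent groups, and let the members of each group be translates $T_{g_l}u$ of one random point $u$. We call the resulting measures on $X^m$ *off-diagonal*. The action has *minimal self-joinings* (MSJ) if, for each $m$, every $m$-fold self-joining is a countable convex combination of off-diagonal measures. For Abelian $G$ this is the classical notion [dJRu]. In general it says that $T$ has only those self-joinings which every free action of $G$ has (Remark 1.3). Our main result is the following.

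**Theorem A.** *Every countably infinite amenable group has a free action which is mixing of all orders and has MSJ. It has continuum many pairwise disjoint actions with these properties.*

For $G=\mathbb Z$, Rudolph's example grew out of Ornstein's random spacers [Or]. MSJ was later established for Chacon's map [dJRaSw], for all mixing rank-one transformations (see [Ki1], [Ry1] and the recent account [Ry2]), and for the totally ergodic non-rigid rank-one transformations with bounded parameters (a theorem of Ryzhikov; see [Da1, Theorem I]). Actions with MSJ, or with the related property of simplicity, have also been built for various particular groups [dJ], [Mad], [Da3]. The closest predecessor of Theorem A that we know is [Da2], where it is proved for direct sums of finite groups.

These examples are of rank one, and this is an obstacle to generalizing them. A rank-one action requires Følner sets each of which almost fills $G$ by its disjoint translates. It is not known whether every amenable group has such sets; compare Weiss's problem on monotileability [We] and the recent work [CeMoRi]. To our knowledge, even the existence of a free action with two-fold MSJ has been open for general amenable groups. We avoid the tiling problem and do not claim that our actions are of rank one.

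Our starting point is Danilenko's paper [Da1]. There, cutting and stacking is replaced by arithmetic data that make sense in any group, namely shapes $F_n$ and sets of centers $C_n$. Joinings of $\mathbb Z$-actions are then computed by averaging over intersections of translated shapes [Da1, Proposition 5.1]. We keep both ideas, but no longer ask the translates $F_nc$ to be disjoint or nested. Two difficulties arise.

- One shape need not fill the group. We use many sparse random layers of tiles of very different sizes, with the larger tiles lying on top. All tiles of one layer carry the same word.
- In a general amenable group, other translates of a shape may cut it into pieces too small for any law of large numbers. We show that, when the centers are random, such pieces are negligible for all joinings at once (Lemma 3.3).

In §1 we introduce the space $\mathcal M$ of shift-invariant measures on $X=A^G$, with $A$ a finite alphabet, that are mixing of all orders. It carries a complete metric $d$, a version of Tikhonov's leash metric [Ti]. For a function $\phi$ on $X^m$, let $M_\mu(\phi)$ be the supremum of its integrals over the off-diagonal measures of $\mu$. In §2 we describe the random $(C,F)$-construction, and in §3 we estimate its self-joinings. The outcome is the following (Theorem 3.4).

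**Theorem B.** *Let $\mu\in\mathcal M$ be finitely dependent, let $\phi:X^m\to[0,1]$ depend on finitely many coordinates and let $\epsilon>0$. There is a finitely dependent $\mu'\in\mathcal M$ such that $d(\mu,\mu')<\epsilon$ and $\int\phi\,d\lambda\le M_\mu(\phi)+\epsilon$ for every $m$-fold self-joining $\lambda$ of $\mu'$.*

Several ingredients have well known sources. Covering by tiles of many scales comes from Ornstein and Weiss [OrWe], and random centers from Lindenstrauss [Li]. Stacking random tiles is Matheron's dead leaves model [Mat]. Random words were used to control joinings of $\mathbb Z$-actions in [Ru] and [FoRuWe].

In §4 we deduce Theorem A from the next result (Theorem 4.1).

**Theorem C.** *For a generic $\mu\in\mathcal M$, the shift action on $(X,\mu)$ is free and has MSJ. For a generic pair in $\mathcal M\times\mathcal M$, the two shift actions are disjoint.*

For $G=\mathbb Z$, Bashtanov showed that a generic mixing transformation is of rank one, and hence has MSJ [Ba]. Approximation of joinings by off-diagonal ones was studied as a generic property by King [Ki2].

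In §5 we draw consequences by the methods of [Ru] and [dJRu] (Theorem 5.1 and Corollary 5.2).

**Theorem D.** *The actions in Theorem A have zero entropy. Their centralizer is the center of $G$, and their non-trivial factors are the quotients by finite normal subgroups. Hence $G$ has a free prime action if and only if it has no non-trivial finite normal subgroup. Also, $G$ has two free actions, mixing of all orders, which are weakly isomorphic but not isomorphic.*

Prime actions of free groups were recently constructed in [AmDuJiSk]. Our method does not apply to non-amenable groups.

## 1. Self-joinings and the space of mixing measures

Throughout, $G$ is a countably infinite amenable group with unit $e$, and $[m]:=\{1,\dots,m\}$. The distance between two distributions $p,p'$ on a finite set is $\max_Z|p(Z)-p'(Z)|$.

### 1.1. Off-diagonal measures and MSJ

Let $T$ be a measure preserving $G$-action on a standard probability space $(X,\mu)$. For a finite set $S$, the diagonal action on $X^S$ is also denoted by $T$. A *joining* of several actions is an invariant probability measure on the product space with the given marginals. We write $J_m(\mu)$ for the set of joinings of $m$ copies of $(X,\mu,T)$. Two actions are *disjoint* if the product measure is their only joining.

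**Definition 1.1.** Let $\mathcal Q$ be a partition of $S$ and let $\mathbf g=(g_l)_{l\in S}\in G^S$. Take independent points $u_b$, $b\in\mathcal Q$, with law $\mu$, and let $b(l)$ be the atom containing $l$. The law $\Delta_{\mathcal Q,\mathbf g}$ of $(T_{g_l}u_{b(l)})_{l\in S}$ is called *off-diagonal*. The countable set of these measures is denoted by $\mathcal E_S(\mu)$. For bounded $\psi:X^S\to\mathbb R$ we put
$$M_\mu(\psi):=\sup_{\Delta\in\mathcal E_S(\mu)}\int\psi\,d\Delta .$$

If $S=\emptyset$, then $X^S$ is a point and $M_\mu(\psi)$ is the value of $\psi$. Marginals and products of off-diagonal measures are off-diagonal. The map $T_s$ sends $\Delta_{\mathcal Q,\mathbf g}$ to $\Delta_{\mathcal Q,s\mathbf g}$. The measure $\Delta_{\mathcal Q,\mathbf g}$ does not change if all $g_l$ with $l$ in one atom are multiplied on the right by the same element.

**Definition 1.2.** A free action has *MSJ* if, for every $m$, each $\lambda\in J_m(\mu)$ is a countable convex combination of measures from $\mathcal E_{[m]}(\mu)$.

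**Remark 1.3.** Let $T$ be free, so that $\mu$ is non-atomic. Normalize $\mathbf g$ by putting $g_l=e$ for the least $l$ in each atom. For $\Delta_{\mathcal Q,\mathbf g}$-almost every point, $x_l=T_gx_{l'}$ holds exactly when $b(l)=b(l')$ and $g=g_lg_{l'}^{-1}$. So different normalized data give mutually singular measures. The map $T_s$ acts on these data by simultaneous conjugation. Therefore a convex combination is invariant exactly when its weights are constant on conjugation orbits, and only finite orbits can carry weight.

Thus MSJ means that the ergodic self-joinings are the uniform averages over finite conjugation orbits. Such averages are self-joinings of every free action. If all non-trivial conjugacy classes of $G$ are infinite, MSJ means that the coordinates of an ergodic self-joining fall into independent groups of equal coordinates.

### 1.2. The leash metric

From now until §5, $A$ is a finite alphabet with at least two letters, one of which is $0$. We put $X:=A^G$ and $(T_gx)(h):=x(hg)$. For $E\subset G$, the law of $x|_E$ under $\mu$ is denoted by $\mu|_E$. A function on $X^S$ is *$L$-local*, where $L\subset G$ is finite and non-empty, if it depends only on $(x_l|_L)_{l\in S}$.

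An invariant probability measure $\mu$ is *mixing of all orders* if, for all cylinders $Z_1,\dots,Z_m$,
$$\mu\Big(\bigcap_lT_{g_l}^{-1}Z_l\Big)\to\prod_l\mu(Z_l)\quad\text{as }g_lg_{l'}^{-1}\to\infty\text{ for all }l\ne l'.$$
Let $\mathcal M$ be the set of these measures. Let $d_m(\mu,\nu)$ be the supremum of the distances between $\mu|_E$ and $\nu|_E$ over all $E$ with $\#E\le m$. Put $d:=\sum_{m\ge1}2^{-m}d_m$. Then $d\le d_m+2^{-m}$, and $d$-convergence implies weak* convergence.

The space $(\mathcal M,d)$ is complete. Indeed, a Cauchy sequence converges on cylinders to an invariant measure, and then it converges in every $d_m$. The set $\bigcap_lT_{g_l}^{-1}Z_l$ depends on a number of coordinates bounded independently of $g_1,\dots,g_m$. So mixing of all orders passes to the limit.

Let $D=D^{-1}\ni e$ be finite. We call sets $E,E'\subset G$ *$D$-separated* if $DE\cap E'=\emptyset$.

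**Lemma 1.4.** *Let $\mu\in\mathcal M$.*

(i) *Each $\mathcal E_S(\mu)$ is weak\* compact.*

(ii) *Given $m$ and $\epsilon>0$, there is $D$ with the following property. If a set $L$ with $\#L\le m$ is partitioned into pairwise $D$-separated sets $E_i$, then $\mu|_L$ is within $\epsilon$ of $\bigotimes_i\mu|_{E_i}$.*

*Proof.* Consider a sequence $\mathbf g^{(n)}\in G^S$. Pass to a subsequence along which each $g_l^{(n)}(g_{l'}^{(n)})^{-1}$ is either constant or tends to infinity. Being constant is an equivalence relation on $S$; let $\mathcal Q'$ be the corresponding partition. On an atom $b$ of $\mathcal Q'$ we have $g_l^{(n)}=g_l^{(1)}h_b^{(n)}$, and $h_b^{(n)}(h_{b'}^{(n)})^{-1}\to\infty$ for $b\ne b'$. Mixing of all orders gives, for every partition $\mathcal Q$,
$$\Delta_{\mathcal Q,\mathbf g^{(n)}}\to\Delta_{\mathcal Q\vee\mathcal Q',\mathbf g^{(1)}},\tag{1-1}$$
where $\vee$ denotes the common refinement. This proves (i).

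If (ii) fails, take counterexamples $L_n=\{g_l^{(n)}\mid l\in S\}$ for sets $D_n\uparrow G$. We may assume that $S$ and the partition $\mathcal Q$ of the indices do not depend on $n$. Then $\mathcal Q'$ refines $\mathcal Q$. The two distributions being compared are the laws of $(x_l(e))_{l\in S}$ under $\Delta_{\{S\},\mathbf g^{(n)}}$ and under $\Delta_{\mathcal Q,\mathbf g^{(n)}}$. By (1-1) they have the same limit, a contradiction. ∎

### 1.3. Finitely dependent measures

An invariant measure is *$D$-dependent* if $x|_E$ and $x|_{E'}$ are independent whenever $E$ and $E'$ are $D$-separated. The restrictions to any family of pairwise $D$-separated sets are then jointly independent. A measure is *finitely dependent* if it is $D$-dependent for some $D$. Such measures belong to $\mathcal M$.

The next lemma is a standard form of Hoeffding's inequality for partly dependent variables [Ho], [Ja].

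**Lemma 1.5.** *Let $\mu$ be $D$-dependent, $1\le\#S\le m$ and $\Delta\in\mathcal E_S(\mu)$. Let $\psi:X^S\to[0,1]$ be $L$-local and put $q:=m^2\#(L^{-1}DL)$. For every non-empty finite $P\subset G$ and every $t>0$,*
$$\Delta\Big\{x\ \Big|\ \frac1{\#P}\sum_{s\in P}\psi(T_sx)>M_\mu(\psi)+t\Big\}\le\exp(-2t^2\#P/q).$$

*Proof.* Write $x_l=T_{g_l}u_{b(l)}$ as in Definition 1.1. The variable $Y_s:=\psi(T_sx)$ has mean at most $M_\mu(\psi)$. It depends only on the restrictions of the $u_b$ to $E_s:=\bigcup_lLsg_l$.

If $E_s$ and $E_{s'}$ are not $D$-separated, then $s'\in L^{-1}DLsg_lg_{l'}^{-1}$ for some $l,l'$. For a given $s$ there are at most $q$ such $s'$, including $s$ itself. Hence $P$ splits into $q$ possibly empty classes, in each of which the $Y_s$ are independent. Hölder's inequality over the classes and Hoeffding's lemma give, for $a>0$,
$$\mathbb E\exp\Big(a\sum_{s\in P}(Y_s-\mathbb EY_s)\Big)\le\exp(qa^2\#P/8).$$
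Apply Markov's inequality with $a=4t/q$. ∎

**Lemma 1.6.** *Let $\mu$ be $D$-dependent, $\#S\le m$ and $L\subset G$ finite. As $\Delta$ runs over $\mathcal E_S(\mu)$, the tuple $(x_l|_L)_{l\in S}$ has at most $(\#(L^{-1}DL)+1)^{m^2}$ different laws.*

*Proof.* Given $\Delta_{\mathcal Q,\mathbf g}$, join $l$ to $l'$ if $b(l)=b(l')$ and $g_lg_{l'}^{-1}\in L^{-1}DL$. Label this edge by $g_lg_{l'}^{-1}$. The restrictions $x_l|_L$ belonging to different connected components are independent. Inside one component, the labels determine the $g_l$ up to a common right factor. So the labeled graph determines the law. ∎

## 2. The random $(C,F)$-construction

### 2.1. Shapes, centers and top tiles

Fix $0<\theta\le1/2$, $k\in\mathbb N$ and non-empty finite sets $F_1,\dots,F_k\subset G$, the *shapes*. Put $n_j:=\#F_j$. Let $\Omega$ be the space of $k$-tuples $\omega=(C_1,\dots,C_k)$ of subsets of $G$, the sets of *centers*. Let $\mathbb P$ be the measure on $\Omega$ under which the events $\{c\in C_j\}$ are independent and have probability $\theta/n_j$. It is invariant under the action
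$$T_g\omega:=(C_1g^{-1},\dots,C_kg^{-1}).$$
A pair $(j,c)$ with $c\in C_j$ is a *tile of layer $j$*. When we say that a tile covers or meets something, we refer to the set $F_jc$.

**Definition 2.1.** Let $s\in G$ and let $j$ be the highest layer in which some tile covers $s$. If exactly one tile $(j,c)$ of this layer covers $s$, it is the *top tile* at $s$. In all other cases $s$ has no top tile. Given *words* $W_1,\dots,W_k\in X$, define $\pi:\Omega\to X$ by
$$\pi(\omega)(s):=\begin{cases}W_j(sc^{-1})&\text{if }(j,c)\text{ is the top tile at }s,\\0&\text{if }s\text{ has no top tile.}\end{cases}$$
We call $\pi_*\mathbb P$ the *random $(C,F)$-measure* with these parameters.

The map $\pi$ is equivariant, and $\pi(\omega)(s)$ depends only on the sets $C_j\cap F_j^{-1}s$. Hence $\pi_*\mathbb P$ is invariant and finitely dependent.

Let $N_j:=\#(C_j\cap F_j^{-1})$ be the number of tiles of layer $j$ covering $e$. Let $N^*:=N_j$ for the largest $j$ with $N_j>0$, and let $N^*:=0$ if there is no such $j$. Enumerate $F_j^{-1}$ and condition on its first element that lies in $C_j$. Since the layers are independent, we obtain:

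$(*)$ given that $j$ is the highest layer covering $e$, the variable $N^*-1$ is stochastically dominated by an unconditioned copy of $N_j$.

**Lemma 2.2.** *Suppose that $2^m\theta\le1/2$.*

(i) *If $\#E\le\beta n_j$ with $\beta\le1$, then $\mathbb E\,(\#(C_j\cap E))^m\le\beta$.*

(ii) *$\mathbb E(N^*)^m\le1+2^{m+1}\theta$.*

*Proof.* For $N:=\#(C_j\cap E)$ we have $1+N^m\le(1+N)^m\le2^{mN}$ and
$$\mathbb E\,2^{mN}\le\exp(2^m\theta\beta)\le1+2^{m+1}\theta\beta .$$
This gives (i). Taking $E=F_j^{-1}$ and using $(*)$ gives (ii). ∎

Fix also a finite set $L_0=L_0^{-1}\ni e$ and put
$$L_j:=L_{j-1}\cup F_jF_j^{-1},$$
$$\partial_j:=\{f\in G\mid L_{j-1}f\text{ meets both }F_j\text{ and }G\setminus F_j\},\qquad\beta_j:=\#\partial_j/n_j.$$
By Følner's criterion, once $L_{j-1}$ is known, $F_j$ can be chosen with $\beta_j$ arbitrarily small and $n_j$ arbitrarily large. This is the only use of amenability in §§1–4.

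Let $\Omega_0$ be the event that $e$ has a top tile and that, for each $i$, every tile of layer $i$ either contains $L_{i-1}$ or misses it.

**Lemma 2.3.** (i) *If $\exp(-k\theta)\le\theta$ and $\sum_j\beta_j\le\theta$, then $\mathbb P(\Omega_0)\ge1-3\theta$.*

(ii) *Let $\omega\in\Omega_0$ and let $(j,c)$ be the top tile at $e$. Then $(j,c)$ is the top tile at every point of $L_{j-1}$, and all tiles of higher layers miss $L_j$.*

*Proof.* (i) The point $e$ is uncovered with probability at most $\exp(-k\theta)$. By $(*)$, $\mathbb P(N^*\ge2)\le\theta$. A tile $(i,c)$ meets $L_{i-1}$ without containing it exactly when $c^{-1}\in\partial_i$. Such a tile exists in layer $i$ with probability at most $\theta\beta_i$.

(ii) The tile $(j,c)$ covers $e$, so it contains $L_{j-1}$. Any other tile of a layer $i\ge j$ misses $e$, so it misses $L_{i-1}$. ∎

### 2.2. Density of the finitely dependent measures

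**Proposition 2.4.** *The finitely dependent measures are dense in $(\mathcal M,d)$, and $(\mathcal M,d)$ is Polish.*

*Proof.* Given $\mu\in\mathcal M$, $m$ and $\epsilon$, take $D$ from Lemma 1.4(ii) and put $L_0:=D$. Choose $k$ and the shapes as in Lemma 2.3(i). Modify Definition 2.1 by giving each tile $(j,c)$ its own word $W_{j,c}$, where these words have law $\mu$ and are independent of each other and of $\omega$. The resulting measure $\nu$ is invariant and finitely dependent.

Let $\#L\le m$. With probability at least $1-3m\theta$ we have $T_t\omega\in\Omega_0$ for all $t\in L$. Fix such an $\omega$ and partition $L$ into sets $E_i$ according to the top tile. By Lemma 2.3(ii) these sets are pairwise $D$-separated. The conditional law of the letters on $L$ is $\bigotimes_i\mu|_{E_i}$. Hence $d_m(\mu,\nu)\le\epsilon+3m\theta$, and density follows.

For a $D$-dependent measure, the law on a set of at most $m$ points is a product of laws on right translates of subsets of $D^m$. So on the set of $D$-dependent measures, $d$ induces the weak* topology, which is separable. There are countably many $D$, so $\mathcal M$ is separable. ∎

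### 2.3. Choice of the parameters

Until Theorem 3.4 we fix a $D$-dependent measure $\mu$, an integer $m\ge2$, a local function $\phi:X^{[m]}\to[0,1]$, and $\theta>0$ with $2^m\theta\le1/2$. We write $M$ for $M_\mu$. Choose a finite symmetric $L_0\supset D$ such that $\phi$ is $L_0$-local, and choose $k$ with $\exp(-k\theta)\le\theta$. Put
$$\alpha:=\frac1{4m},\qquad\delta_0:=\theta k^{-m},\qquad\Psi_1:=\{\phi\}.$$

We choose $F_j$ and $W_j$ for $j=1,\dots,k$ in turn. Before step $j$ we have the set $L_{j-1}$, a number $\delta_{j-1}>0$, and a finite family $\Psi_j$ of local functions $\psi:X^S\to[0,1]$, where $S\subset[m]$ depends on $\psi$.

Given $F_j$ and $W_j$, such a function $\psi$ and a non-empty $B\subset S$ determine a function $\psi^{j,B}:X^{S\setminus B}\to\{0,1\}$. Namely, $\psi^{j,B}(y)=1$ if and only if there is $(f_l)_{l\in B}\in F_j^B$ such that the set $P:=\bigcap_{l\in B}F_jf_l^{-1}$ satisfies
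$$\#P\ge n_j^{1/2}\quad\text{and}\quad\frac1{\#P}\sum_{s\in P}\psi\Big(T_s\big((T_{f_l}W_j)_{l\in B},\,y\big)\Big)>M(\psi)+\delta_{j-1}.\tag{2-1}$$
Thus $\psi^{j,B}$ marks the configurations $y$ that correlate too well with some overlap of copies of $W_j$. If $\psi$ is $L$-local, then $\psi^{j,B}$ is $LF_jF_j^{-1}$-local. We put
$$\delta_j:=\frac{\delta_{j-1}}{4n_j^m},\qquad\Psi_{j+1}:=\Psi_j\cup\{\psi^{j,B}\mid\psi\in\Psi_j,\ \emptyset\ne B\subset S\}.$$
For $\emptyset\ne E\subset L\subset G$, let $Q_j(L,E):=\{c\in G\mid L\cap F_jc=E\}$.

**Lemma 2.5.** *At each step, $F_j$ and $W_j$ can be chosen so that:*

(I) *$\beta_j\le(\delta_{j-1}/m)^m$;*

(II) *$2^mn_j^{-1/4}\le\theta/k$ and $2mn_j\exp(-\theta n_j^\alpha/3)\le\theta/k$;*

(III) *if $\#L\le m$, $\#Q_j(L,E)\ge n_j^{1/2}$ and $c$ is uniformly distributed on $Q_j(L,E)$, then the law of $(W_j(tc^{-1}))_{t\in E}$ is within $\theta$ of $\mu|_E$;*

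(IV) *$M(\psi^{j,B})\le\delta_j$ for all $\psi\in\Psi_j$ and all non-empty $B\subset S$.*

*Proof.* Let $F_j$ run along a Følner sequence, so that $n:=n_j\to\infty$. Then (I) and (II) hold eventually. Choose $W_j$ at random with law $\mu$. We show that (III) and (IV) hold with probability tending to $1$.

Condition (III) is unchanged if $L$ and $E$ are translated on the right, so we may assume that $e\in E$. Then $F_jc\subset F_jF_j^{-1}$ for $c\in Q_j(L,E)$, so we may also assume that $L\subset F_jF_j^{-1}$. This leaves at most $2^mn^{2m}$ pairs $(L,E)$. For each pair and each $Z\subset A^E$, apply Lemma 1.5 with $\#S=1$ and $P=Q_j(L,E)^{-1}$ to the indicator of $\{x\mid x|_E\in Z\}$. Here $q\le m^4\#D$. So (III) fails with probability at most
$$2^{(\#A)^m}\,2^mn^{2m}\exp\big(-2\theta^2n^{1/2}/(m^4\#D)\big),$$
which tends to $0$.

For (IV), fix an $L$-local $\psi\in\Psi_j$ and a set $B$. Let $y$ be independent of $W_j$ and have law $\Delta\in\mathcal E_{S\setminus B}(\mu)$. For each $(f_l)_{l\in B}$, the law of $((T_{f_l}W_j)_{l\in B},y)$ belongs to $\mathcal E_S(\mu)$. Lemma 1.5 therefore gives
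$$\mathbb E\int\psi^{j,B}\,d\Delta\le n^m\exp(-2\delta_{j-1}^2n^{1/2}/q),$$
where $q=m^2\#(L^{-1}DL)$ does not depend on $F_j$.

Apply Lemma 1.6 to the set $LF_jF_j^{-1}$. It shows that $M(\psi^{j,B})$ is the maximum of at most $R:=((\#L)^2n^4\#D+1)^{m^2}$ of these integrals, over a list of measures $\Delta$ that does not depend on $W_j$. By Markov's inequality, $M(\psi^{j,B})>\delta_j$ with probability at most
$$4n^{2m}R\,\delta_{j-1}^{-1}\exp(-2\delta_{j-1}^2n^{1/2}/q).$$
This tends to $0$, and the number of pairs $(\psi,B)$ is fixed. ∎

We fix parameters satisfying (I)–(IV) and put $\mu':=\pi_*\mathbb P$. By (I), $\beta_j\le\delta_0\le\theta/k$, so Lemma 2.3(i) applies.

### 2.4. The new measure is close to the old one

**Proposition 2.6.** $d_m(\mu,\mu')\le(4m+1)\theta$.

*Proof.* Fix $L$ with $\#L\le m$. For each $j$, the sets $Q_{j,E}:=Q_j(L,E)$, $\emptyset\ne E\subset L$, are finite and disjoint. Condition on all the numbers $N_{j,E}:=\#(C_j\cap Q_{j,E})$. The sets $C_j\cap Q_{j,E}$ are then independent, and each is uniformly distributed among the subsets of $Q_{j,E}$ of the prescribed size.

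These numbers determine which points of $L$ have a top tile. For each such point they also determine the pair $(j,E)$ for which that tile has layer $j$ and center in $Q_{j,E}$. Necessarily $N_{j,E}=1$ for this pair. So the following event $H$ depends only on the numbers $N_{j,E}$:

- each point of $L$ has a top tile;
- points $t,t'\in L$ with $t'\in Dt$ have the same top tile;
- $N_{j,E}=0$ whenever $\#Q_{j,E}<n_j^{1/2}$.

The first two conditions hold if $T_t\omega\in\Omega_0$ for all $t\in L$. By Lemma 2.3 and (II),
$$\mathbb P(\Omega\setminus H)\le3m\theta+\sum_j2^m\theta n_j^{-1/2}\le(3m+1)\theta .$$

Fix values of the $N_{j,E}$ for which $H$ holds, and partition $L$ into sets $E_i$ according to the top tile. The centers of these tiles are independent and uniformly distributed on their sets $Q_{j,E}$, where $E\supset E_i$. By (III), the conditional law of $\pi(\omega)|_L$ is within $m\theta$ of $\bigotimes_i\mu|_{E_i}$. The sets $E_i$ are pairwise $D$-separated, so this product equals $\mu|_L$. ∎

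## 3. Self-joinings of random $(C,F)$-measures

Fix $\lambda\in J_m(\mu')$. Disintegrate $\mathbb P=\int\mathbb P_x\,d\mu'(x)$ over $\pi$ and put
$$\Lambda:=\int\mathbb P_{x_1}\times\dots\times\mathbb P_{x_m}\,d\lambda(x_1,\dots,x_m).$$
This is an invariant measure on $\Omega^m$. All its marginals equal $\mathbb P$, and it projects onto $\lambda$. We use no other property of $\Lambda$. Points of $\Omega^m$ are written $\bar\omega=(\omega_1,\dots,\omega_m)$.

### 3.1. Flags and cells

A *flag* on $S\subset[m]$ is a tuple $\xi=(j_l,f_l)_{l\in S}$ with $j_l\in[k]$ and $f_l\in F_{j_l}$. Its *type* is $\mathbf j=(j_l)_{l\in S}$. A flag lists, for each $l\in S$, a possible tile $(j_l,f_l^{-1})$ of $\omega_l$ covering $e$. Define its *weight* and its *configuration* by
$$w(\xi):=\Lambda\{\bar\omega\mid f_l^{-1}\in C_{j_l}(\omega_l)\text{ for all }l\in S\},\qquad x(\xi):=(T_{f_l}W_{j_l})_{l\in S}\in X^S.$$

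For each layer $j$ occurring in $\mathbf j$, the *$j$-cell* of $\xi$ is
$$P_j(\xi):=\bigcap_{l:\,j_l=j}F_jf_l^{-1}.$$
It contains $e$ and is contained in $L_j$. Let $P(\xi)$ be the cell of the lowest layer occurring in $\mathbf j$. We call $\xi$

- *thick* if $\#P_j(\xi)\ge n_j^{1/2}$ for every $j$ occurring in $\mathbf j$;
- *inner* if $P(\xi)f_l\subset F_{j_l}$ for every $l\in S$.

The empty flag is thick and has weight $1$.

Let $\xi$ be inner and let $s\in P(\xi)$. Then $s\xi:=(j_l,sf_l)_{l\in S}$ is a flag of the same type, and
$$P_j(s\xi)=P_j(\xi)s^{-1},\qquad x(s\xi)=T_sx(\xi),\qquad w(s\xi)=w(\xi).\tag{3-1}$$
The last equality follows from the invariance of $\Lambda$. Hence $s\xi$ is inner, and it is thick if $\xi$ is. The sets $\{s\xi\mid s\in P(\xi)\}$ partition the thick inner flags of a given type. We call them *classes*.

**Lemma 3.1.** *Let $\mathbf j$ be a type on $S\neq\emptyset$ with lowest layer $j$. The flags of type $\mathbf j$ have total weight at most $1$. Those that are not inner have total weight at most $\delta_{j-1}$.*

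*Proof.* The total weight is $\int\prod_{l\in S}N_{j_l}(\omega_l)\,d\Lambda$. By Hölder's inequality and Lemma 2.2(i), it is at most $\prod_l\|N_{j_l}\|_m\le1$.

Suppose that $\xi$ is not inner. Then $P(\xi)f_l\not\subset F_{j_l}$ for some $l$, and necessarily $j_l>j$. Since $P(\xi)\subset L_j\subset L_{j_l-1}$, we have $f_l\in\partial_{j_l}$. For a fixed $l$, replace the $l$-th factor in the integral by $\#(C_{j_l}(\omega_l)\cap\partial_{j_l}^{-1})$. The same argument and (I) bound the weight of the flags with $f_l\in\partial_{j_l}$ by $\beta_{j_l}^{1/m}\le\delta_{j-1}/m$. Now sum over $l$. ∎

### 3.2. Thick flags

**Lemma 3.2.** *Let $1\le j\le k+1$ and let $\psi\in\Psi_j$ be defined on $X^S$. Let $\mathbf j$ be a type on $S$ all of whose entries are at least $j$.*

(i) *Summing over the thick flags of type $\mathbf j$, we have*
$$\sum_\xi w(\xi)\psi(x(\xi))\le M(\psi)+3\delta_{j-1}.$$

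(ii) *Let $S\ne\emptyset$. Let $v$ be a function on the thick inner flags of type $\mathbf j$ which is constant on classes and satisfies $0\le v\le w$. Summing over these flags, we have*
$$\sum_\xi v(\xi)\psi(x(\xi))\le(M(\psi)+\delta_{j-1})\sum_\xi v(\xi)+\delta_{j-1}.$$

*Proof.* We use induction on $\#S$. If $S=\emptyset$, the sum in (i) equals $M(\psi)$.

Let $S\ne\emptyset$. The families $\Psi_j$ increase and the numbers $\delta_j$ decrease, so we may assume that $j$ is the lowest layer of $\mathbf j$. Put $B:=\{l\mid j_l=j\}$, and let $\xi'$ denote the restriction of $\xi$ to $S\setminus B$.

Since $v$ is constant on classes, (3-1) allows us to replace $\psi(x(\xi))$ on the left side of (ii) by
$$\bar\psi(\xi):=\frac1{\#P(\xi)}\sum_{s\in P(\xi)}\psi(T_sx(\xi)).$$
Since $\xi$ is thick and $\psi\le1$, the definition (2-1) gives
$$\bar\psi(\xi)\le M(\psi)+\delta_{j-1}+\psi^{j,B}(x(\xi')).$$
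The flag $\xi'$ is thick, and $v(\xi)\le w(\xi)\le w(\xi')$. Each $\xi'$ arises from at most $n_j^m$ flags $\xi$. Apply the inductive hypothesis (i) to $\psi^{j,B}\in\Psi_{j+1}$ and use (IV):
$$\sum_\xi v(\xi)\psi^{j,B}(x(\xi'))\le n_j^m\big(M(\psi^{j,B})+3\delta_j\big)\le4n_j^m\delta_j=\delta_{j-1}.$$
This proves (ii). To obtain (i), take $v=w$ in (ii) and use both assertions of Lemma 3.1. ∎

### 3.3. Thin flags

For $\bar\omega\in\Omega_0^m$, let $(j_l,c_l)$ be the top tile of $\omega_l$ at $e$. We call $\xi(\bar\omega):=(j_l,c_l^{-1})_{l\in[m]}$ the *top flag*. Let $\Theta$ be the set of $\bar\omega\in\Omega_0^m$ whose top flag is not thick.

**Lemma 3.3.** $\Lambda(\Theta)\le7m^2\theta$.

*Proof.* Fix $j$ and write $F:=F_j$, $n:=n_j$ and $a(c):=\#(F\cap Fc)$. Then $\sum_{c\in G}a(c)=n^2$. Call $c$ *big* if $a(c)\ge n^{1-\alpha}$, and *small* otherwise. There are at most $n^{1+\alpha}$ big elements. Say that $\omega$ is *$j$-regular* if
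$$\#\{c\in C_j\mid c\text{ is big}\}\le2\theta n^\alpha\qquad\text{and}\qquad\sum_{c\in C_j\text{ small}}\frac{a(c)}{n^{1-\alpha}}\le2\theta n^\alpha .$$
Each left side is a sum $Y$ of independent $[0,1]$-valued variables, with $\mathbb EY\le\sigma:=\theta n^\alpha$. Since $2^y\le1+y$ on $[0,1]$, we have $\mathbb E2^Y\le\exp\sigma$, and so $\mathbb P(Y>2\sigma)\le\exp(-\sigma/3)$. By (II),
$$\Lambda\{\text{some }\omega_l\text{ is not }j\text{-regular}\}\le2m\exp(-\theta n^\alpha/3)\le\frac\theta{kn}.\tag{3-2}$$

For $l\in[m]$, consider the sets
$$F\cap\bigcap_{l'\in B}Fc_{l'},\qquad B\subset[m]\setminus\{l\},\quad c_{l'}\in C_j(\omega_{l'}).$$
Let $U_{l,j}(\bar\omega)\subset F$ be the union of those among them that have fewer than $n^{1/2}$ elements. Suppose that all $\omega_{l'}$ are $j$-regular. The sets involving a small center cover at most $2m\theta n$ points. There are at most $(n^\alpha+1)^m\le2^mn^{1/4}$ other sets. So, by (II),
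$$\#U_{l,j}\le2m\theta n+2^mn^{3/4}\le(2m+1)\theta n.\tag{3-3}$$

Let $H_{l,j}$ be the event that $e\in C_j(\omega_l)$ and no tile of $\omega_l$ of a layer above $j$ meets $F$. A fixed point of $F$ is missed by a given layer with probability at most $\exp(-\theta)$. Hence
$$\Lambda(H_{l,j})\le\frac\theta n\exp(-\theta(k-j)).\tag{3-4}$$

Now let $\bar\omega\in\Theta$. Choose $j$ such that the $j$-cell of the top flag has fewer than $n_j^{1/2}$ elements. Choose $l$ with $j_l=j$, and put $f:=c_l^{-1}\in F_j$. We have $F_jc_l\subset L_j$, so Lemma 2.3(ii) gives $T_{f^{-1}}\bar\omega\in H_{l,j}$. Translating the cell on the right by $f$ shows that $f\in U_{l,j}(T_{f^{-1}}\bar\omega)$. By the invariance of $\Lambda$,
$$\Lambda(\Theta)\le\sum_{l,j}\sum_{f\in F_j}\Lambda\big(H_{l,j}\cap\{f\in U_{l,j}\}\big)=\sum_{l,j}\int_{H_{l,j}}\#U_{l,j}\,d\Lambda .$$
By (3-2), (3-3) and (3-4), the right side is at most
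$$m\sum_{j=1}^k\Big((2m+1)\theta^2\exp(-\theta(k-j))+\frac\theta k\Big).$$
Since $\theta\sum_{i\ge0}\exp(-\theta i)\le2$, this is at most $(4m^2+3m)\theta\le7m^2\theta$. ∎

### 3.4. The approximation theorem

We can now prove Theorem B.

**Theorem 3.4.** *Let $\mu$ be finitely dependent, let $\phi:X^m\to[0,1]$ be local and let $\epsilon>0$. There is a finitely dependent $\mu'$ such that $d(\mu,\mu')<\epsilon$ and*
$$\int\phi\,d\lambda\le M_\mu(\phi)+\epsilon\quad\text{for all }\lambda\in J_m(\mu').$$

*Proof.* We may add variables on which $\phi$ does not depend. This does not change $M_\mu(\phi)$, and every self-joining extends to a self-joining of higher order. So we may assume that $m\ge2$ and $2^{-m}<\epsilon/2$. Construct $\mu'$ as in §2.3, and take $\lambda$ and $\Lambda$ as above.

For an inner flag $\xi=(j_l,f_l)_{l\in[m]}$, let $V(\xi)$ be the event that, for each $l$,

- $f_l^{-1}\in C_{j_l}(\omega_l)$, and
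- no tile of $\omega_l$ of a layer above $j_l$ meets $P(\xi)$.

Put $v(\xi):=\Lambda(V(\xi))\le w(\xi)$. For $s\in P(\xi)$ we have $V(s\xi)=T_sV(\xi)$, so $v$ is constant on classes.

If $\bar\omega\in V(\xi)$, then $j_l$ is the highest layer of $\omega_l$ covering $e$. So $\bar\omega$ lies in at most $\prod_lN^*(\omega_l)$ of the events $V(\xi)$. By Hölder's inequality and Lemma 2.2(ii), the sum over the inner flags of all types satisfies
$$\sum_\xi v(\xi)\le1+2^{m+1}\theta.\tag{3-5}$$

Let $\bar\omega\in\Omega_0^m$, let $\xi$ be its top flag and let $j$ be the lowest layer of $\xi$. Then $P(\xi)\subset L_j$. By Lemma 2.3(ii), the flag $\xi$ is inner and $\bar\omega\in V(\xi)$. By the same lemma, $\pi(\omega_l)$ agrees with $T_{f_l}W_{j_l}$ on $L_0$. Hence $\phi(\pi(\omega_1),\dots,\pi(\omega_m))=\phi(x(\xi))$, and therefore
$$\int\phi\,d\lambda\le\Lambda(\Omega^m\setminus\Omega_0^m)+\Lambda(\Theta)+\sum_{\xi\text{ thick, inner}}v(\xi)\phi(x(\xi)).$$

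Apply Lemma 3.2(ii) with $j=1$ to each of the $k^m$ types, and use (3-5). The last sum is at most
$$(M(\phi)+\delta_0)(1+2^{m+1}\theta)+k^m\delta_0\le M(\phi)+(2^{m+1}+3)\theta .$$
Together with Lemmas 2.3(i) and 3.3 this gives
$$\int\phi\,d\lambda\le M(\phi)+(2^{m+1}+7m^2+3m+3)\theta .$$
By Proposition 2.6, $d(\mu,\mu')\le(4m+1)\theta+2^{-m}$. It remains to take $\theta$ small enough in terms of $m$ and $\epsilon$. ∎

## 4. Generic mixing actions have MSJ

**Theorem 4.1.** (i) *The measures $\mu$ for which $(X,\mu,T)$ is free and has MSJ form a comeager subset of $\mathcal M$.*

(ii) *The pairs $(\mu_1,\mu_2)$ for which the two shift actions are disjoint form a comeager subset of $\mathcal M\times\mathcal M$.*

*Proof.* (i) We first treat freeness. For $g\ne e$, the set $Z_g:=\{x\mid T_gx=x\}$ is closed. So $\{\mu\mid\mu(Z_g)<1/r\}$ is open for each $r\in\mathbb N$.

To see that it is dense, start with a finitely dependent $\mu$. Replace each letter, independently with probability $\eta$, by a uniformly random letter. The new measure $\nu$ is finitely dependent, and $d_m(\mu,\nu)\le m\eta$. There are infinitely many disjoint pairs $\{h,hg\}$. Given the original configuration, each of them independently receives two different letters with probability at least $\eta^2/2$. So $\nu(Z_g)=0$. By Proposition 2.4, freeness is generic.

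Next, for a local $\phi:X^m\to[0,1]$ and $\epsilon>0$, put
$$\mathcal U(\phi,\epsilon):=\Big\{\mu\in\mathcal M\ \Big|\ \sup_{\lambda\in J_m(\mu)}\int\phi\,d\lambda<M_\mu(\phi)+\epsilon\Big\}.$$
If $\mu_n\to\mu$ and $\lambda_n\in J_m(\mu_n)$, then every weak* limit point of $(\lambda_n)$ lies in $J_m(\mu)$. So the supremum is upper semicontinuous in $\mu$. The function $\mu\mapsto M_\mu(\phi)$ is a supremum of continuous functions, so it is lower semicontinuous. Hence $\mathcal U(\phi,\epsilon)$ is open.

Let $\mu$ be finitely dependent. For all $\mu'$ close enough to $\mu$ we have $M_{\mu'}(\phi)>M_\mu(\phi)-\epsilon/2$. By Theorem 3.4, there are such $\mu'$ arbitrarily close to $\mu$ for which the supremum is at most $M_\mu(\phi)+\epsilon/2$. So $\mathcal U(\phi,\epsilon)$ is dense, by Proposition 2.4.

Let $\mu$ belong to $\mathcal U(\phi,1/r)$ for all $r$, all $m$ and all local $\phi$ with rational values in $[0,1]$. This is a comeager condition. Let $\lambda\in J_m(\mu)$. By uniform approximation and rescaling, $\int\phi\,d\lambda\le M_\mu(\phi)$ for every continuous real $\phi$. By the Hahn–Banach theorem, $\lambda$ lies in the weak* closed convex hull of $\mathcal E_{[m]}(\mu)$.

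The set $\mathcal E_{[m]}(\mu)$ is compact by Lemma 1.4(i). So $\lambda$ is the barycenter of a probability measure on it. Since the set is countable, $\lambda$ is a countable convex combination of off-diagonal measures.

(ii) For a local $\phi:X^2\to[0,1]$ and $\epsilon>0$, consider the pairs $(\mu_1,\mu_2)$ such that
$$\sup_\rho\int\phi\,d\rho<\int\phi\,d(\mu_1\times\mu_2)+\epsilon,$$
where $\rho$ runs over their joinings. As in (i), this set is open.

To prove that it is dense, take finitely dependent $\mu_1,\mu_2$. Regard $\mu:=\mu_1\times\mu_2$ as a finitely dependent measure over the alphabet $A\times A$. Put
$$\widetilde\phi((x_1,y_1),(x_2,y_2)):=\phi(x_1,y_2).$$
Under every off-diagonal measure of $\mu$, the points $x_1$ and $y_2$ are independent. So $M_\mu(\widetilde\phi)=\int\phi\,d(\mu_1\times\mu_2)$.

Apply Theorem 3.4 to $\mu$ and $\widetilde\phi$ with a small $\eta$ in place of $\epsilon$. The two marginals $\mu_1',\mu_2'$ of the resulting measure $\mu'$ are finitely dependent and are within $\eta$ of $\mu_1,\mu_2$. Every joining $\rho$ of $\mu_1'$ and $\mu_2'$ lifts, by relatively independent extension, to a self-joining of $\mu'$ under which $(x_1,y_2)$ has law $\rho$. Hence $\int\phi\,d\rho\le\int\phi\,d(\mu_1\times\mu_2)+\eta$. For small $\eta$, the pair $(\mu_1',\mu_2')$ therefore belongs to our set.

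Intersect these sets over rational-valued $\phi$ and $\epsilon=1/r$. For a pair in the intersection, using $\phi$ and $1-\phi$ shows that every joining equals $\mu_1\times\mu_2$. ∎

*Proof of Theorem A.* The space $\mathcal M$ is non-empty and Polish. It has no isolated points: by Theorem 4.1, an isolated point would give a free action disjoint from itself. Mycielski's theorem [Ke, Theorem 19.1] says that, given a comeager subset of a non-empty perfect Polish space and a comeager set of pairs, the subset contains a Cantor set all of whose pairs of distinct points lie in the given set of pairs. Apply it to the two sets of Theorem 4.1. ∎

## 5. Factors, centralizer and weak isomorphism

An action is *prime* if it has no invariant sub-$\sigma$-algebras other than the trivial and the full one. Two actions are *weakly isomorphic* if each is a factor of the other.

**Theorem 5.1.** *Let $T$ be a free mixing $G$-action on $(X,\mu)$ with MSJ.*

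(i) *Each non-trivial invariant sub-$\sigma$-algebra is the algebra of $H$-invariant sets for a finite normal subgroup $H$ of $G$.*

(ii) *Let $I$ be finite or countable. Every factor map $\rho:(X^I,\mu^I)\to(X,\mu)$ has the form $\rho(x)=T_zx_i$, where $i\in I$ and $z$ is central in $G$. In particular, the centralizer of $T$ is $\{T_z\mid z\text{ is central}\}$.*

(iii) *$T$ has zero entropy.*

*Proof.* (i) Let $\mathcal A$ be such an algebra. Let $H$ be the set of $g$ such that $T_g$ fixes every set in $\mathcal A$ modulo $\mu$. It is a normal subgroup, and it is finite by mixing.

By MSJ, the relatively independent self-joining over $\mathcal A$ has the form $a\,\mu\times\mu+\sum_ga_g\mu_g$, where $\mu_g$ is the law of $(x,T_gx)$. This joining vanishes on $Z\times(X\setminus Z)$ for each $Z\in\mathcal A$. Hence $a=0$, and $a_g=0$ for $g\notin H$. Thus $\mathbb E(f\mid\mathcal A)=\sum_{g\in H}a_g\,f\circ T_g$. So every $H$-invariant function is $\mathcal A$-measurable. The converse holds by the definition of $H$.

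(ii) Almost surely the points $x_i$ lie in different orbits. The event that $\rho(x)$ lies in none of these orbits is invariant, so it has measure $0$ or $1$. If it has measure $1$, then by MSJ the joining of $\rho(x)$ with any finite set of coordinates is the product measure. Then $\rho(x)$ is independent of $x$, which is impossible.

Therefore $\rho(x)=T_{g(x)}x_{i(x)}$ with uniquely determined $g(x)$ and $i(x)$. The function $i(x)$ is invariant, hence constant. Also $g(T_hx)=hg(x)h^{-1}$. So a level set of $g(\cdot)$ of positive measure is invariant under a subgroup of finite index. By mixing it has full measure. Thus $g(\cdot)$ is a constant, and this constant is central.

(iii) A free ergodic action of $G$ with positive entropy has Bernoulli factors of every smaller entropy [OrWe]. It therefore has uncountably many factors, whereas (i) allows only countably many. ∎

**Corollary 5.2.** *Let $G$ be a countably infinite amenable group.*

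(i) *$G$ has a free prime action if and only if it has no non-trivial finite normal subgroup.*

(ii) *$G$ has two free actions, mixing of all orders, which are weakly isomorphic but not isomorphic.*

*Proof.* (i) If $G$ has no such subgroup, the actions of Theorem A are prime by Theorem 5.1(i). If $H$ is such a subgroup, then the $H$-invariant sets form a non-trivial proper factor of any free action.

(ii) Take $T$ from Theorem A. Let $R$ be the diagonal action on $X^{\mathbb N}$, and let $R'$ be its quotient by the flip of the first two coordinates. The coordinates $x_3,x_4,\dots$ define a factor map from $R'$ onto $R$. So $R$ and $R'$ are weakly isomorphic, and both are free and mixing of all orders.

The factor maps from $R$ onto $T$ generate the full $\sigma$-algebra. By Theorem 5.1(ii), each factor map from $R'$ onto $T$ is a function of some $x_i$ with $i\ge3$. These maps do not generate the $\sigma$-algebra of $R'$, since the unordered pair $\{x_1,x_2\}$ is independent of them. Hence $R$ and $R'$ are not isomorphic. ∎
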